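\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\Zcl}{\operatorname{Zcl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\st}[1]{\medbreak\noindent{\bf #1.}\ }

\begin{document}

\title{Ax-Schanuel and the Riemann-Hilbert correspondence in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex curve of positive genus, and let $n\ge1$. The Riemann-Hilbert correspondence is a complex analytic isomorphism
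$$M_{\rm dR}\rightarrow M_B$$
between two algebraic varieties: the moduli space of rank $n$ flat connections on $X$, and the variety of characters of rank $n$ representations of $\pi_1(X)$ [17]. Let $\Theta\subset M_{\rm dR}\times M_B$ be its graph. The Ax-Schanuel problem is to bound the intersections of $\Theta$ with algebraic subvarieties.

For $n=1$ the correspondence is an isomorphism of groups. Simpson [16] showed that subvarieties algebraic on both sides are cosets (see also [12]), and Pila and Tsimerman [14] derived this from an Ax-Schanuel theorem. For $n>1$ there is no group law, but there is still the Atiyah-Bott-Goldman symplectic form $\Omega$ [5]. We prove an Ax-Schanuel theorem in terms of this form, for every curve and in every rank.

By an {\it analytic subvariety\/} $U\subset\Theta$ we mean an irreducible, locally closed analytic subset. We identify it with its image on either side, and write $\Zcl(U)$ for its Zariski closure in $M_{\rm dR}\times M_B$. We write $\rk(U)$ for the generic rank of $\Omega$ on $U$, an even integer between $0$ and $\dim U$. This makes sense even when $U$ lies in the singular locus; see \S3.

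\st{1.1. Definition} An irreducible closed subvariety $S$ is {\it bi-algebraic\/} if it is algebraic in both $M_{\rm dR}$ and $M_B$.

\st{1.2. Definition} An analytic subvariety $U\subset S$ is {\it coisotropic in $S$\/} if $\rk(U)\le 2\dim U-\dim S$.

\medbreak

Examples of bi-algebraic subvarieties are the whole space and the locus of connections with trivial determinant. Where $S$ is smooth and symplectic, Definition 1.2 is the usual one. In particular it includes all Lagrangian subvarieties, algebraic or not.

The main result, Theorem 4.1, is the inequality
$$\dim\Zcl(U)\ \ge\ 3\dim U-\rk(U)$$
for every analytic subvariety $U\subset\Theta$. There is no genericity assumption on $X$ or on $U$. For coisotropic $U$ this is the full Ax-Schanuel statement, with no exceptions.

\st{1.3. Theorem} {\it Let $S$ be bi-algebraic, let $Z\subset S\times S\subset M_{\rm dR}\times M_B$ be an algebraic subvariety, and let $U$ be an irreducible component of $Z\cap\Theta$. If $U$ is coisotropic in $S$ then
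$$\dim Z\ge\dim U+\dim S.$$
The hypothesis holds whenever $U$ has codimension at most one in $S$. In particular, if $\dim S=2$ it holds for every $U$ of positive dimension.}

\medbreak

Thus an atypical component is never Lagrangian and never a hypersurface. Examples with $\dim S=2$ are obtained by pulling back rank two connections from $\mathbb P^1$ with four orbifold points; these are the Painlev\'e VI spaces with rational exponents. The theorem gives an Ax-Lindemann statement in both directions.

\st{1.4. Corollary} {\it Let $V$ be coisotropic in a bi-algebraic $S$. If $V$ is algebraic on one side of the correspondence, then it is Zariski dense in $S$ on the other side.}

\st{Proof of Corollary 1.4} Let $W$ be the Zariski closure on the other side. Theorem 1.3, applied to the product of $V$ and $W$, gives $\dim W\ge\dim S$.\ \qed

\medbreak

For the ${\rm SL}_2$-opers this is the theorem of Dumas and Kent [2] that Bers slices are Zariski dense.

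Theorem 1.3 needs some hypothesis on $U$, even for $n=1$. Suppose the Jacobian is simple of dimension at least two, and take a non-zero holomorphic $1$-form with a vanishing period. The line that it spans is atypical, yet lies in no proper bi-algebraic subvariety. We do not classify the atypical components that are not coisotropic. For these we have only the bound of Theorem 4.1.

The proof takes place at infinity, where a connection is approximated by a Higgs field and so by rank one data on a spectral curve. The use of exponential growth to prove transcendence of monodromy goes back to Simpson [15]. We use the formulation of the WKB approximation by Katzarkov, Noll, Pandit and Simpson [8], and the abelianization idea of Gaiotto, Moore and Neitzke [4]. We have no control on where $U$ meets infinity, so singular and non-reduced spectral curves must be allowed throughout. In \S2 we show that the periods of the spectral curve are valuations of algebraic functions of the monodromy. In \S3 we show that $\Omega$ degenerates to the intersection form of the spectral curve. In \S4 these facts are transferred to $U$ by the maximum principle. Other groups and higher dimensional $X$ are treated in \S6.

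\section{Harmonic norms on a local system}

A {\it valued field\/} $K$ will have a real non-archimedean absolute value that is trivial on $\Q$. Put $\m=\{c:|c|<1\}$. A basis $(e_a)$ of a normed $K$-vector space is {\it orthogonal\/} if $\|\sum c_ae_a\|=\max|c_a|\,\|e_a\|$. A norm with an orthogonal basis induces norms on tensor powers, exterior powers and extensions of scalars.

We use three standard facts [7, 1]. Every valued field embeds in an algebraically closed Hahn field $\kappa((t^{\R}))$, which is spherically complete. A spherically complete extension of $K$ contains a spherically complete $K'\supset K$ with the same value group and residue field as $K$. Over a spherically complete field, every seminorm on a finite dimensional space has the form $\max_j r_j|\phi_j|$, for finitely many linear forms $\phi_j$.

\st{2.1. Definition} Let $\V$ be a $K$-local system on $X$. A {\it harmonic norm\/} on $\V$ is a family of norms $\|\cdot\|_p$ on the fibres, for $p$ outside a finite set $\Delta$, with the following property. The set $X\setminus\Delta$ is covered by discs ({\it charts\/}), each having a flat basis $(e_a)$ that is orthogonal at all its points, with $F_a(p)=\log\|e_a\|_p$ harmonic. We require the holomorphic $1$-forms $\lambda_a$ defined by $dF_a=\re\lambda_a$ to be bounded, uniformly in the chart. Such a basis is called {\it adapted}.

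\medbreak

The norms are then Lipschitz in $p$. So the subharmonic functions below are bounded near $\Delta$, and extend across it. The first lemma is a form of the uniqueness of harmonic maps to buildings (cf.\ [6]).

\st{2.2. Lemma} {\it Take two harmonic norms on $\V$, possibly equal, and adapted bases $(e_a)$, $(e_a')$ for them on a common chart. After reordering, the functions $F_a-F'_a$ are constant. Moreover some basis on this chart is adapted to both norms.}

\st{Proof} Write $e_a=\sum_b M_{ba}e'_b$. The logarithm of the operator norm of the identity of $\wedge^i\V$, from the first norm to the second, is the maximum of the harmonic functions
$$\log|\det M_{JI}|+\sum_{b\in J}F'_b-\sum_{a\in I}F_a,\qquad |I|=|J|=i.$$
It is subharmonic on $X$, and so is constant.

Choose an entry $M_{ba}$ attaining the maximum for $i=1$ at some point. By the maximum principle it attains it on the whole chart, so $F'_b-F_a$ is constant. Clearing its row and column by elementary operations therefore replaces the two bases by adapted bases with the same functions $F$ and $F'$. The operator norm on $\wedge^{i}$ of the remaining block is the quotient of the norms of the whole matrix on $\wedge^{i+1}$ and $\wedge^1$, so it is constant. By induction we make $M$ diagonal.\ \qed

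\medbreak

Hence the multiset $\{\lambda_a\}$ depends only on $\V$. Its symmetric functions define a point $b$ of the Hitchin base
$$B=\bigoplus_{i=1}^nH^0(X,K_X^{\otimes i}).$$
For any $b\in B$ let $\Sigma\to X$ be the normalization of the reduced spectral curve, $\lambda$ its tautological $1$-form, and $m$ the multiplicity, a locally constant function on $\Sigma$. Put
$$H=H^1(\Sigma,\R),\qquad P(b)=[\re\lambda]\in H,\qquad \langle\alpha,\beta\rangle=\int_\Sigma m\,\alpha\wedge\beta .$$
We always take $\Delta$ non-empty, and large enough that distinct branches of $\lambda$ take distinct values outside it.

Now let $(e_a)$, $(e'_a)$ be adapted bases for one norm on overlapping charts. Then $|M_{ba}|\le\exp(F_a-F'_b)$ on the overlap. If $\lambda_a\ne\lambda'_b$ the inequality is strict, by the maximum principle. The same holds for $M^{-1}$. So the determinants of the diagonal blocks of $M$, one for each branch, form a cocycle on $\Sigma$ (away from $\Delta$) with values in $K^\times/(1+\m)$. Let $\tau_\gamma\in K^\times/(1+\m)$ be its holonomy around a loop $\gamma$, with the sign chosen so that
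\begin{equation}
\log|\tau_\gamma|=\int_\gamma m\re\lambda .
\end{equation}
By Lemma 2.2, $\tau_\gamma$ also depends only on $\V$.

\st{2.3. Proposition} {\it For local systems admitting a harmonic norm, $b$ and $\tau_\gamma$ depend only on the character. If this is the character of a local system over a subfield $K_0\subset K$, then $\tau_\gamma$ has a representative in $K_0^\times$.}

\st{Proof} First consider a local system $\W$ with a family of norms given on each chart by
$$\|s\|_p=\max_j|\phi_j(s)|\exp G_j(p),$$
for finitely many flat linear forms $\phi_j$ and harmonic functions $G_j$ with uniformly bounded differentials. We claim that this norm is harmonic. For a flat basis $(s_i)$ put
$$G=\max_I\Big(\log|\det(\phi_j(s_i))_{j\in I}|+\sum_{j\in I}G_j\Big).$$
If $I$ attains the maximum at $p$, then by Cramer's rule the basis dual to $(\phi_j)_{j\in I}$ is orthogonal at $p$, with norms $\exp G_j(p)$. Thus $G=\log\|\wedge_i s_i\|$. This function is subharmonic, and changes by constants under monodromy. So $dd^cG$ is a positive exact current on $X$, and vanishes. Hence a single $I$ attains the maximum on the whole chart, and the claim follows.

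Apply this to a sub-local system $\W\subset\V$, taking for $\phi_j$ the coordinates in an adapted basis $(e_j)$. The resulting basis of $\W$, together with the $e_j$ for $j\notin I$, is an adapted basis of $\V$. In such bases the transition matrices are block triangular. So $\W\oplus\V/\W$ has a harmonic norm with the same $b$ and $\tau_\gamma$. We may therefore pass to the semisimplification, and this proves the first assertion.

For the second we may assume that $K$ is spherically complete and $\V=\V_0\otimes K$, with $\V_0$ defined over $K_0$. Take $K_0\subset K_0'\subset K$ spherically complete, with the same value group and residue field as $K_0$. The absolute value of each coordinate in an adapted basis restricts to a seminorm on $\V_0\otimes K_0'$. So the restricted norms have the form considered above, and are harmonic. They may be used to compute $\tau_\gamma$. Finally $K_0'^\times/(1+\m)=K_0^\times/(1+\m)$.\ \qed

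\section{Degenerating connections}

Let $M_{\rm Hod}\to\mathbb A^1$ be the moduli space of semistable $\hbar$-connections of rank $n$ and degree zero. We recall the following from [17, 18]. Its fibre over $\hbar\neq0$ is identified with $M_{\rm dR}$ by $x\mapsto\hbar x$. Its fibre over $0$ is the Higgs moduli space $M_{\rm Dol}$, and $\lim_{\hbar\to0}\hbar x$ exists for every $x$. The Hitchin map $h:M_{\rm Dol}\to B$ is proper; we normalize it as the characteristic polynomial of minus the Higgs field. Finally, $M_{\rm Hod}$ is a good quotient of a space of framed objects carrying a universal family. Every compact subset of $M_{\rm Hod}$ is the image of a compact set of framed objects [11].

It follows from Gronwall's inequality that, for each regular function $g$ on $M_B$,
\begin{equation}
|g(x)|^{\hbar}\ \hbox{ is bounded, for $0<\hbar\le1$ and $\hbar x$ in a compact set.}
\end{equation}

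Suppose that $\hbar_j\to0^+$ and $\hbar_jx_j\to x_0\in M_{\rm Dol}$. Passing to a subsequence, lift this to a convergent sequence of framed objects. In suitable local frames the flat sections satisfy $\hbar_j\,ds=\Phi_js$, where $\Phi_j$ converges uniformly to a matrix of $1$-forms with characteristic polynomial $b=h(x_0)$.

Fix a non-principal ultrafilter, and take limits along it. Let $\K$ be the ring of complex sequences $(c_j)$ with $|c_j|^{\hbar_j}$ bounded, modulo those with $\lim|c_j|^{\hbar_j}=0$. It is a valued field under $|c|=\lim|c_j|^{\hbar_j}$, with value group $\R_{>0}$, in which $\C$ is trivially valued. The same construction on flat sections, using a Hermitian metric on the universal bundle, gives a $\K$-local system $\V$ with norms
$$\|s\|_p=\lim|s_j(p)|^{\hbar_j},\qquad p\in X.$$
These are Lipschitz in $p$. By the singular value decomposition, any two of them have a common orthogonal basis. For two points $p,q$ joined by a path, let $\vec d(p,q)$ be the vector of the numbers $\log(\|e_a\|_q/\|e_a\|_p)$ for such a basis, in decreasing order. The sum of its first $i$ entries is the logarithm of the greatest stretch on $\wedge^i\V$, and the sum of its last $i$ entries is that of the least.

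Call a singular triangle in $X$ {\it flat\/} if the branches $\lambda_1,\dots,\lambda_n$ of $b$ can be defined on it, and $\V$ has a flat basis on it, orthogonal at the three vertices, such that $\log\|e_a\|$ changes by $\int\re\lambda_a$ along each edge. Steps (a)--(c) below follow [8], where the eigenvalues are assumed generically distinct.

\st{3.1. Proposition} {\it The norms $\|\cdot\|_p$ form a harmonic norm, with invariant $b=h(x_0)$. The fundamental class of $X$ is represented by a sum of flat triangles.}

\st{Proof} (a) Call a smooth path in $X\setminus\Delta$ {\it transverse\/} if distinct branches $\re\lambda_a$ take distinct values on each of its tangent vectors. We claim that, for a transverse path from $p$ to $q$,
\begin{equation}
\vec d(p,q)=\Big(\int\re\lambda_a\Big)_a\quad\hbox{in decreasing order.}
\end{equation}
Along the path the flat sections of the $i$-th exterior power satisfy $\hbar_js'=\Phi_j(t)s$, with $\Phi_j\to\Phi$. Let $\alpha(t)$ be the greatest real part of an eigenvalue of $\Phi(t)$. For $\epsilon>0$ choose a smooth family of Hermitian forms with $\re(\Phi s,s)\le(\alpha+\epsilon)|s|^2$. This bounds the sum of the first $i$ entries of $\vec d$ by $\int\alpha$, which is the sum predicted by (3).

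Suppose that the $i$-th and $(i+1)$-st branches are distinct, or that $i=n$. Then a single simple eigenvalue has real part $\alpha$. Choose the Hermitian forms so that its eigenline is orthogonal to the invariant complement, and $\re(\Phi s,s)\le(\alpha-\epsilon)|s|^2$ on that complement. For large $j$ the cone of vectors whose component on the eigenline is the larger one is invariant. Solutions in this cone grow at the rate $(\alpha+o(1))/\hbar_j$. So the bound is an equality for these $i$. Since the partial sums of $\vec d$ are concave in $i$, it is an equality for all $i$.

(b) Suppose that $\vec d(p,q')=\vec d(p,q)+\vec d(q,q')$, and write $\vec d(p,q)=(d_a)$. Let $(e_a)$ be orthonormal at $p$ and orthogonal at $q'$, ordered by decreasing norm at $q'$. We claim that it is orthogonal at $q$, with $\log\|e_a\|_q=d_a$. The vector $e_1\wedge\dots\wedge e_a$ has the greatest stretch from $p$ to $q'$, and so also from $p$ to $q$. Likewise $e_a\wedge\dots\wedge e_n$ has the least. The natural contraction
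$$\wedge^a\V\otimes\wedge^{n-a+1}\V\to\V\otimes\wedge^n\V$$
does not increase norms, and takes the product of these two vectors to $\pm e_a\otimes(e_1\wedge\dots\wedge e_n)$. Hence $\log\|e_a\|_q\le d_a$. As $\sum d_a=\log\|e_1\wedge\dots\wedge e_n\|_q$, the claim follows.

(c) At a point outside $\Delta$ choose a transverse direction. Take a small thin rhombus around the point, with long diagonal $pq'$ in this direction. For $q$ in the rhombus the segments $pq$, $qq'$, $pq'$ are transverse, with the same ordering of the branches. By (3) and (b), one basis is orthogonal throughout the rhombus, with $d\log\|e_a\|=\re\lambda_a$. So the rhombus is a chart, and the first assertion is proved. Every triangle in a chart is flat.

(d) Let $p\in\Delta$. On a ramified cover of a small disc around $p$, with coordinate $w$, the functions $F_a=\re\int_p\lambda_a$ are single valued. Let $G$ range over $|w|^2$ and the non-zero differences $F_a-F_b$. There is a smooth vector field $v$ on a punctured disc with $vG=\mu_GG$ for all $G$, where each $\mu_G$ is a positive function. Indeed, blow up over $w=0$ until each $G$ is locally a unit times a monomial in real analytic coordinates $y_i$. Each exceptional coordinate divides each $G$. So the sum of the $y_i\partial/\partial y_i$ over the exceptional coordinates has the required property locally, and these fields can be patched by a partition of unity.

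The trajectories of $v$ issue from $p$, and those that avoid the zeros of the functions $G$ are transverse. By (3) and continuity, $\vec d(p,q)$ is the vector $(F_a(q))$, in decreasing order, for all $q$ near $p$.

Let $q$ lie on a small circle around $p$. Let $q^-$ be a slightly earlier point of its trajectory, in a chart around $q$. For each difference $G$, either $G(q^-)=0$ or $G(q)/G(q^-)>1$. Hence, for $q'$ near $q$, the vectors $(F_a(q^-))$ and $(F_a(q')-F_a(q^-))$ are decreasing for a common ordering. So $\vec d(p,q')=\vec d(p,q^-)+\vec d(q^-,q')$, and by (b) the cone from $p$ over the segment $q^-q'$ is a flat triangle.

By compactness of the circle, finitely many such segments form a closed zigzag going once around $p$. The zigzags for all $p\in\Delta$ together bound a chain in $X\setminus\Delta$ whose triangles lie in charts. Adding the cones gives the required cycle.\ \qed

\medbreak

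Note that the charts in (c) depend only on $b$. Each remains a chart under small deformations of $b$ in which the multiplicities of the branches do not change.

We next recall the form $\Omega$. Let $\rho$ be a representation of $\pi_1(X)$ over a commutative $\Q$-algebra $A$. Evaluating the $2$-cocycle
$$(g,g')\mapsto\tr(g^{-1}dg\wedge dg'\,g'^{-1})$$
on $\rho_*[X]$ gives $\Omega_\rho\in\Omega^2_{A/\Q}$. Over a field it depends only on the character of $\rho$, as the cocycle is additive on block triangular matrices. The generic point of an irreducible subvariety $W\subset M_B$ is the character of a representation over a finite extension of $\C(W)$, so we obtain a rational $2$-form on $W$. On the locus of irreducible representations it is a non-zero multiple of Goldman's form. We define $\rk(U)$ using the Zariski closure $W$ of $U$ in $M_B$.

For a field $K$, the group $H_2({\rm GL}(K),\Z)=K_2(K)\oplus\wedge^2K^\times$ is generated by the classes of pairs of commuting diagonal matrices [10]. Hence, as in [3], over a field we can write
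\begin{equation}
\Omega_\rho=\sum_{i<j}\omega_{ij}\,d\log f_i\wedge d\log f_j,\qquad\omega_{ij}\in\Z,\quad f_1,\dots,f_N\in K^\times .
\end{equation}
Let $\omega$ denote the alternating form on $\R^N$ with coefficients $\omega_{ij}$.

\st{3.2. Proposition} {\it Let $\V$ be as above, and suppose that {\rm(4)} holds over $\K$ for a representation with the character of $\V$. Put $\ell=(\log|f_i|)\in\R^N$. Then $(\ell,P(b))$ lies in a rational subspace of $\R^N\oplus H$ on which the forms $\omega$ and $2\langle\ ,\,\rangle$ agree.}

\medbreak

In other words, the valuation of the $K_2$-class of $\V$ is a multiple of the Sah-Arnoux-Fathi invariant of $\re\lambda$. For ${\rm SL}_2$, the relation of $\Omega$ at infinity to Thurston's intersection form is known [13, 9].

\st{Proof} Extend scalars to a Hahn field. Each $\Q$-linear map $\chi:\R\to\Q$ gives a derivation $D_\chi$, which multiplies each monomial $c$ by $\chi(\log|c|)$. Thus
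$$|D_\chi c-\chi(\log|c|)c|<|c|\qquad(c\ne0).$$
By (4), $\Omega(D_\chi,D_{\chi'})\equiv\omega(\chi\ell,\chi'\ell)$ modulo $\m$. The vectors $(\chi\ell,\chi P)$ span the smallest rational subspace containing $(\ell,P)$. So it suffices to show that
\begin{equation}
\Omega(D_\chi,D_{\chi'})\equiv2\langle\chi P,\chi'P\rangle\pmod\m .
\end{equation}

The pairs consisting of a $D_\chi$-connection and a $D_{\chi'}$-connection on a vector space form an affine space. Their differences $(a,a')$, $(c,c')$ are pairs of endomorphisms, with the alternating form $\tr(ac'-ca')$. Define the {\it area\/} of a triangle in this space to be the value of the form on two consecutive sides. This extends additively to closed polygons.

Take a cycle representing $[X]$, and choose a pair $\delta(p)$ on $\V_p$ for each vertex $p$. The sum of the areas of the triangles is independent of all choices. Taking every vertex at the base point shows that it equals $\Omega(D_\chi,D_{\chi'})$.

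A basis $e=(e_a)$ that is orthogonal at $p$ determines a pair $\delta^e(p)$, whose first member is defined by $e_a\mapsto\chi(\log\|e_a\|_p)e_a$, and the second likewise. The first member takes any $s\neq0$ to $\chi(\log\|s\|_p)s$ plus a vector of norm less than $\|s\|_p$. We deduce:
\begin{itemize}
\item[(i)] for two such bases, $\delta^e(p)-\delta^{e'}(p)$ has norm less than $1$ at $p$;
\item[(ii)] if $e$ is orthogonal at $p$ and $q$, then $\delta^e(q)-\delta^e(p)$ is diagonal with rational entries, and so has norm at most $1$ at both points.
\end{itemize}
Use the cycle of Proposition 3.1, and take each $\delta(p)$ of the form $\delta^e(p)$. For an edge $pq$ and a basis $e$ orthogonal at both ends, consider the area of the quadrilateral
$$\delta(p),\ \delta(q),\ \delta^e(q),\ \delta^e(p).$$
Changing $e$ changes this area by that of four triangles. By (i) and (ii), each has one side of norm less than $1$, and another of norm at most $1$, at the same point. So the area modulo $\m$ depends only on the edge, and these areas cancel in the cycle.

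Hence in each flat triangle we may replace $\delta$ by $\delta^e$, for the basis $e$ of that triangle. If its consecutive edges are $\gamma_1,\gamma_2$, and $z_{ai}=\int_{\gamma_i}\re\lambda_a$, its area becomes
$$\sum_a\big(\chi(z_{a1})\chi'(z_{a2})-\chi'(z_{a1})\chi(z_{a2})\big).$$
The lifts of the triangles along the branches form the fundamental cycle of $\Sigma$, weighted by $m$. So the total is the value of $\chi P\cup\chi'P-\chi'P\cup\chi P$ on this cycle. This is (5).\ \qed

\section{Main Theorem}

\st{4.1. Theorem} (Ax-Schanuel in arbitrary rank) {\it For every analytic subvariety $U\subset\Theta$,}
$$\dim\Zcl(U)\ge3\dim U-\rk(U).$$

We shall attach to $U$ an integer $d$, measuring its limit in the Hitchin base, and bound $d$ from both sides. Put $Y=\Zcl(U)$.

We may assume that $U$ is closed. Indeed, let $U'$ be the smallest closed analytic subset of $\Theta$ containing it. This is irreducible, and has the same Zariski closure. A general point of $U$ is a smooth point of $U'$ at which $\Omega$ has its generic rank. Thus $\rk(U')\le\rk(U)+2(\dim U'-\dim U)$, and the theorem for $U'$ implies it for $U$. Put $u=\dim U$ and $r=\rk(U)$.

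Let $W$ be the normalization of the Zariski closure of $U$ in $M_B$, in a finite extension of its function field over which there is a representation $\rho$ with the generic character. Replace $U$ by a component of its preimage that dominates it. Then $U$ is a closed, Zariski dense, analytic subset of the affine variety $W$, and is finite over $M_{\rm dR}$.

Choose a countable algebraically closed field $k_0\subset\C$ over which $X,Y,W,\rho$ are defined, and put $A=k_0[W]$. Choose distinct non-zero $f_1,\dots,f_N\in A$, including a set of generators, with product $f$, such that $\rho$ is defined and (4) holds over $A[1/f]$. The bound (2) holds for $g\in A$, since $g$ is integral over $k_0[M_B]$.

By a {\it limit\/} we mean the data $x_0\in M_{\rm Dol}$, $b=h(x_0)$ and $\nu:A\to\R_{\ge0}$ arising from sequences $\hbar_j\to0^+$ and $x_j\in U$ with
$$\hbar_jx_j\to x_0,\qquad|g(x_j)|^{\hbar_j}\to\nu(g)\quad(g\in A).$$
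The limits with $b$ in a given compact set form a compact metrizable space. Each limit gives $\K$ and $\V$ as in \S3, and a homomorphism $A\to\K$ with $|g|=\nu(g)$. Call a limit {\it good\/} if $\nu(f)>0$. Good limits exist: take $x_j$ constant, with $f(x_j)\ne0$. Let $U_0\subset M_{\rm Dol}$ be the closure of the set of points $x_0$ of good limits. Then $h(U_0)$ is closed in $B$.

Let $B'\subset B$ be an irreducible $k_0$-subvariety of least dimension containing a non-empty open subset $O$ of $h(U_0)$. Shrinking $O$, we may assume that it lies in a small coordinate ball $B^\circ$ in the smooth locus of $B'$, over which the curves $\Sigma$ form a holomorphic family with constant multiplicities. We identify their cohomology groups with a fixed $H$, and give $H$ a Euclidean norm.

Let $v$ be a tangent vector to $B^\circ$. Contracting the corresponding variation of $\Sigma\to T^*X$ with the symplectic form of $T^*X$ gives a holomorphic $1$-form $\lambda_v$ on $\Sigma$. It represents the derivative of $[\lambda]$, is complex linear in $v$, and vanishes only for $v=0$. Thus $dP(v)=[\re\lambda_v]$, and we may assume that $P$ embeds $B^\circ$ in $H$. By the Riemann bilinear relations,
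\begin{equation}
\langle\ ,\,\rangle\ \hbox{ is non-degenerate on $dP(L)$, for every complex subspace } L\subset T_bB'.
\end{equation}

Let $\Lambda\subset H$ be a rational subspace of least dimension containing the image of a non-empty open subset of $O$, and replace $O$ by this subset. For $b\in O$ define the real subspace
$$L_b=\{v\in T_bB':dP(v)\in\Lambda\}.$$
By semicontinuity, after shrinking $O$ once more,
$$c=\dim_\C(L_b\cap iL_b),\qquad d=\dim_\C(L_b+iL_b)$$
are constant on $O$. We have
\begin{equation}
c+d=\dim_\R L_b\le\dim\Lambda,\qquad d\le\dim B'.
\end{equation}

\st{4.2. Proposition} {\it We have $\dim Y\ge u+2d$.}

\st{Proof} By Baire's theorem and the minimality of $B'$ and $\Lambda$, some $b_0\in O$ is generic in $B'$ over $k_0$ and has $P(b_0)$ in no proper rational subspace of $\Lambda$. The periods of $\re\lambda$ at $b_0$ then span a $\Q$-vector space of dimension $\dim\Lambda$.

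Let $x_0\in U_0$ lie over $b_0$. It comes from a limit, not necessarily a good one. Let $K\subset\K$ be generated over $k_0$ by the image of $A$ and by the coordinates of $(\hbar_jx_j)$ in an affine chart of $M_{\rm Hod}$ around $x_0$. Then $\trd_{k_0}K\le\dim Y+1$, the extra one accounting for $\hbar$. The character of $\V$ comes from a representation over a finite extension of $K$. So by (1) and Proposition 2.3, the value group of $K$ has rational rank at least $\dim\Lambda$. By Abhyankar's inequality, the residue field of $K$ has transcendence degree at most $\dim Y+1-\dim\Lambda$.

The coordinates of $(\hbar_jx_j)$ are bounded, so they reduce to a point $\bar x$ of $M_{\rm Hod}$ over the residue field. A $k_0$-polynomial vanishing at $\bar x$ tends to zero along the sequence, and so vanishes at $x_0$. On the other hand $\hbar$ vanishes at $x_0$ but not at $\bar x$, since $\hbar_j^{\hbar_j}\to1$. Therefore $\trd_{k_0}k_0(x_0)\le\dim Y-\dim\Lambda$.

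It follows that $U_0\cap h^{-1}(b_0)$ is covered by countably many subvarieties of dimension at most
$$s=\dim Y-\dim\Lambda-\dim B'.$$
By Baire's theorem we can choose $x_0$ so that a neighbourhood of $x_0$ in this fibre lies in one of them. By (7) it now suffices to prove $u\le s+c$. Suppose that $u>s+c$.

Embed a neighbourhood of $x_0$ in $M_{\rm Hod}$ in an affine space, and extend $h$ holomorphically to it. Choose a linear map $\sigma$ to $\C^s$ and a small closed ball $\mathcal B$ around $x_0$, with $h(U_0\cap\mathcal B)\subset O$, such that
\begin{equation}
\hbox{no point of $U_0\cap\partial\mathcal B$ has $h=b_0$ and $\sigma=\sigma(x_0)$.}
\end{equation}
Near $b_0$ let $q$ be the sum of the squared absolute values of local holomorphic equations for $B'$, and of the functions $\re\int_\gamma\lambda$ for $\gamma$ in a basis of $\Lambda^\perp$. Here the periods are extended holomorphically from $B'$ to $B$. Then $q$ vanishes on $O$, and its Levi form at $b_0$ is semipositive with kernel $L_{b_0}\cap iL_{b_0}$. Choose a linear map $t:B\to\C^c$ that is injective on this kernel. For large $C$ the function
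$$\phi(b)=Cq(b)-|b-b_0|^2$$
is plurisubharmonic on the fibres of $t$ near $b_0$. We take $\mathcal B$ small enough for this to apply on $h(\mathcal B)$.

Take a good limit, given by $(\hbar_j,x_j)$, whose point $x'$ is near $x_0$. Consider the $x\in U$ with $\hbar_jx\in\mathcal B$ at which $\sigma$ and $t\circ h$ have the same values as at $\hbar_jx_j$. They form a compact set which, over the interior of $\mathcal B$, is analytic and of positive dimension at each point. On it the function
$$\phi(h(\hbar_jx))+\epsilon\hbar_j\log|f(x)|\qquad(\epsilon>0)$$
is plurisubharmonic. So it attains its maximum over $\partial\mathcal B$. Letting $j\to\infty$ we obtain a good limit $x''\in\partial\mathcal B$ with
$$\sigma(x'')=\sigma(x'),\qquad\phi(h(x''))\ge\phi(h(x'))-O(\epsilon).$$
Now let $\epsilon\to0$, and then $x'\to x_0$. We obtain a point of $U_0\cap\partial\mathcal B$ with $\sigma=\sigma(x_0)$ and $\phi\circ h\ge0$. As $q$ vanishes on $O$, this point lies over $b_0$. This contradicts (8).\ \qed

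\medbreak

For the other bound we need to know that the periods are given by the same algebraic functions at all nearby limits.

\st{4.3. Lemma} {\it Let $(b^*,\nu^*)$ be a good limit with $b^*\in O$, and let $\gamma$ be a loop on $\Sigma$ avoiding $\Delta$. There are $g,g'\in A$, with $\nu^*(gg')>0$, having the following property. If $(b_i,\nu_i)$ are limits with $\nu_i\to\nu^*$, and with $b_i$ in a compact subset of $O$, then $b_i\to b^*$, and for large $i$ the curve of $b_i$ satisfies}
$$\int_\gamma m\re\lambda=\log\nu_i(g)-\log\nu_i(g').$$

\st{Proof} Let $K$ be the fraction field of $A/\ker\nu^*$, valued by $\nu^*$. Since $\nu^*(f)>0$, the representation $\rho$ specializes to $K$. By Proposition 2.3, the invariant $\tau_\gamma$ of this limit is represented by some $g/g'\in K^\times$.

It suffices to prove the assertions along a subsequence of any given sequence, so suppose that $b_i\to b'\in O$. Let $\K_i,\V_i$ belong to the $i$-th limit. Let $\K_\infty$ be the valued field of bounded sequences in $\prod\K_i$, modulo those tending to zero along a non-principal ultrafilter. Define $\V_\infty$ in the same way. Each chart of $b'$ is a chart of $\V_i$ for large $i$, and adapted bases of the $\V_i$, normalized at a point, give an adapted basis of $\V_\infty$. So $\V_\infty$ has a harmonic norm with invariant $b'$.

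The map $A\to\K_\infty$ induces $\nu^*$, so $K$ is a valued subfield of $\K_\infty$. In a common valued extension over $K$, the local system $\V_\infty$ and the local system of $(b^*,\nu^*)$ have the same character. By Proposition 2.3, $b'=b^*$ and $\tau_\gamma(\V_\infty)$ is represented by $g/g'$. It is also represented by the sequence $(\tau_\gamma(\V_i))$, computed in fixed charts. Hence $\tau_\gamma(\V_i)$ is represented by $g/g'$ for infinitely many $i$. Now apply (1).\ \qed

\st{4.4. Proposition} {\it We have $2d\ge2u-r$.}

\st{Proof} The plan is to find points of $U$ whose tangent spaces converge, in logarithmic coordinates, to a subspace of $dP(L_b)\otimes\C$, in such a way that $\Omega$ converges to the intersection form.

{\it Step 1: choice of a limit.} Take a good limit with base point $b_1\in O$, and a closed ball $\mathbb B\subset B$ centred at $b_1$ with $\mathbb B\cap h(U_0)\subset O$. Choose a compact $\mathcal N\subset M_{\rm Hod}$ that meets $M_{\rm Dol}$ in $h^{-1}(\mathbb B)$, and contains $h^{-1}({\rm int}\,\mathbb B)$ in its interior. Let $C_g$ be the bound in (2) for $g\in A$ on $\mathcal N$.

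Let $\mathcal L$ be the compact space of limits with $b\in\mathbb B$. On its good points put $\ell=(\log\nu(f_i))\in\R^N$ and
$$\Psi=a\cdot\ell+w\cdot P(b)-|P(b)-P(b_1)|^2+\sum_{g\in A}\epsilon_g\nu(g),$$
and put $\Psi=-\infty$ elsewhere. Here $(a,w)\in\R_{>0}^N\times H$ is a small parameter, and the $\epsilon_g>0$ are fixed with $\sum\epsilon_gC_g$ small. Then $\Psi$ is continuous, and its maximum is attained only at good limits with $b$ in the interior of $\mathbb B$.

By Proposition 3.2, at each good limit $(\ell,P)$ lies in one of the countably many rational subspaces $E\subset\R^N\oplus H$ on which $\omega=2\langle\ ,\,\rangle$. For each $E$, the parameters for which the maximum is attained at a point with $(\ell,P)\in E$ form a closed set. By Baire's theorem one of these sets has an interior point. Fix this $E$ and this parameter. Adding a small vector of $E^\perp$ to the parameter does not change the maximum value. So, for some $\epsilon>0$, at all good points of $\mathcal L$,
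\begin{equation}
\Psi+\epsilon\dist((\ell,P),E)\le\max\Psi .
\end{equation}
Let $(b^*,\nu^*)$ be a maximum point, and $(\ell^*,P^*)\in E$ its coordinates.

{\it Step 2: a test function depending only on $\nu$.} Apply Lemma 4.3 to a basis of loops. We obtain an $H$-valued function $\xi(\nu)$, linear in finitely many $\log\nu(g)$ with $\nu^*(g)>0$, that equals $P(b)$ whenever $\nu$ is near $\nu^*$. Choose a finite set $\mathcal G\subset A$, containing these $g$ and the $f_i$, such that for small $\delta>0$ the following holds. On
$$\mathcal L_\delta=\{|\nu(g)-\nu^*(g)|\le\delta\ \hbox{ for all }g\in\mathcal G\}\subset\mathcal L,$$
every limit is good, has $b$ in the interior of $\mathbb B$, and has $P(b)=\xi(\nu)$. Fix $\eta>0$ so small that, for each $g\in\mathcal G$, the function
$$\tfrac12\epsilon_gy-\eta(y-\nu^*(g))^2,\qquad 0\le y\le C_g,$$
is convex and increasing in $\log y$. Put
$$Q(\ell,\xi)=\dist((\ell,\xi),E)^2+\dist(\xi,\Lambda)^2+\dist(\xi,P(B^\circ))^2 .$$
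This is smooth near $(\ell^*,P^*)$, and its last two terms vanish on $\mathcal L_\delta$. For $C>0$ define
\begin{align*}
\Psi_C(\nu)={}&a\cdot\ell+w\cdot\xi-|\xi-P(b_1)|^2+CQ(\ell,\xi)\\
&+\sum_{g\in A}\epsilon_g\nu(g)-\eta\sum_{g\in\mathcal G}(\nu(g)-\nu^*(g))^2 .
\end{align*}
Take $\delta$ small in terms of $C$. By (9), $\Psi_C$ attains its maximum on $\mathcal L_\delta$ at $\nu^*$, and only at points where $\nu=\nu^*$ on $\mathcal G$.

{\it Step 3: the maximum principle on $U$.} Let $(\hbar_j,x_j)$ give the limit $(b^*,\nu^*)$. Substituting $|g(x)|^{\hbar_j}$ for $\nu(g)$ makes $\Psi_C$ a continuous function on the compact set
$$\{x\in U:\ \hbar_jx\in\mathcal N,\ \ \big||g(x)|^{\hbar_j}-\nu^*(g)\big|\le\delta\ \hbox{ for all }g\in\mathcal G\},$$
which contains $x_j$ in its interior for large $j$. Let $\beta\not\equiv0$ be a holomorphic function on the Stein space $U$ that vanishes on its singular locus. Add to $\Psi_C$ a positive multiple of $\log|\beta|$, so small that the maximum value changes by less than $1/j$ and the added term is less than $1/j$. Let $x_j'$ be a maximum point. It is a smooth point of $U$.

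Any limit arising from a subsequence of $(\hbar_j,x'_j)$ maximizes $\Psi_C$ on $\mathcal L_\delta$. So, for large $j$, the point $x'_j$ is an interior point of the compact set, and the values of $(\ell,\xi)$ at $x'_j$ tend to $(\ell^*,P^*)$.

Near $x'_j$ the map $(\ell,\xi)$ is the real part of a holomorphic map $\zeta$ to $\C^N\oplus H_\C$, whose first $N$ coordinates are $\hbar_j\log f_i$. As the $f_i$ generate $A$, the space $\mathcal K_j=d\zeta(T_{x_j'}U)$ has dimension $u$. By (4) we have $\zeta^*\omega=\hbar_j^2\Omega$, so $\omega$ has rank at most $r$ on $\mathcal K_j$.

By the choice of $\eta$, the function that we maximized is the sum of a plurisubharmonic function and the smooth function
$$a\cdot\ell+w\cdot\xi-|\xi-P(b_1)|^2+CQ(\ell,\xi)+\tfrac12\sum_i\epsilon_{f_i}\exp\ell_i .$$
So the Levi form of this smooth function is non-positive at $x'_j$. Let $\mathcal K^C$ be an accumulation point of the $\mathcal K_j$ in the Grassmannian. For $v=(v',v'')\in\mathcal K^C$ we obtain
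$$\alpha|v'|^2+C\,{\rm Hess}\,Q(v,\bar v)\le2|v''|^2,$$
where the Hessian is taken at $(\ell^*,P^*)$, and $\alpha>0$ does not depend on $C$.

Finally let $\mathcal K$ be an accumulation point of the $\mathcal K^C$ as $C\to\infty$. It has dimension $u$, and $\omega$ has rank at most $r$ on it. The inequality shows that $\mathcal K$ injects into $H_\C$, and that it lies in the kernel of the semipositive form ${\rm Hess}\,Q$. Thus $\mathcal K\subset E_\C$, and its image in $H_\C$ lies in $dP(L_{b^*})\otimes\C$. Since $\omega=2\langle\ ,\,\rangle$ on $E$, the intersection form has rank at most $r$ on this image.

By (6), the space $dP(L_{b^*}+iL_{b^*})\otimes\C$ is symplectic of dimension $2d$. On a subspace of dimension $u$ the form has rank at least $2u-2d$. Hence $r\ge2u-2d$.\ \qed

\st{Proof of Theorem 4.1} By Propositions 4.2 and 4.4,
$$\dim Y\ge u+2d\ge3u-r.\qed$$

\section{Proof of Theorem 1.3}

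\noindent{\bf Proof of Theorem 1.3.} Since $\Zcl(U)\subset Z$, Theorem 4.1 and Definition 1.2 give
$$\dim Z\ge3\dim U-\rk(U)\ge\dim U+\dim S.$$
Next apply Theorem 4.1 to $S$ itself, whose Zariski closure lies in $S\times S$. We find $\rk(S)=\dim S$, so $\dim S$ is even. If $U$ has codimension one in $S$ then $\dim U$ is odd, and therefore
$$\rk(U)\le\dim U-1=2\dim U-\dim S.$$
If $U$ has codimension zero there is nothing to check.\ \qed

\medbreak

Suppose that $Z$ is irreducible and that $U$ meets the locus where $S$ is smooth and symplectic. Then the {\it excess\/} $\dim U+\dim S-\dim Z$ is non-negative, so the inequality of Theorem 1.3 is an equality. For such a $U$, coisotropic or not, Theorem 4.1 can be restated as follows: {\it the excess is at most the rank of $\Omega$ on the symplectic orthogonal of a general tangent space of $U$.}

Equality holds in Theorem 4.1 for every coisotropic subvariety of $S$ that is algebraic on one side. In particular the constant $3$ cannot be increased.

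\section{A variant}

Now let $X$ be a smooth connected projective variety of any dimension, and $G$ a connected complex reductive group. Choose a faithful representation $G\subset{\rm GL}_n$, and a smooth curve $X'\subset X$ such that $\pi_1(X')\to\pi_1(X)$ is surjective; one exists by the Lefschetz theorem. Restriction gives maps
$$M_{\rm dR}(X,G)\to M_{\rm dR}(X',{\rm GL}_n),\qquad M_B(X,G)\to M_B(X',{\rm GL}_n).$$
They are algebraic, are compatible with the Riemann-Hilbert correspondence [17], and have finite fibres [19]. Define $\Omega$ on the source by pull-back. When $X$ is a curve this is the Atiyah-Bott-Goldman form of the trace pairing on the Lie algebra of $G$.

\st{6.1. Theorem} {\it Theorems 4.1 and 1.3 and Corollary 1.4 hold for $M_{\rm dR}(X,G)$ and $M_B(X,G)$.}

\st{Proof} If $X'$ has genus zero the moduli spaces are points. Otherwise, shrink $U$ so that restriction embeds it. Its image $U'$ has the same dimension and rank, and $\dim\Zcl(U')\le\dim\Zcl(U)$. So Theorem 4.1 for $U'$ gives the same inequality for $U$. The other statements follow from it as before.\ \qed

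\bigbreak
\centerline{References}
\medskip

\begin{enumerate}
\item[1.] S. Bosch, U. G\"untzer and R. Remmert, {\it Non-Archimedean analysis}, Springer, 1984.
\item[2.] D. Dumas and R. P. Kent IV, Bers slices are Zariski dense, {\it J. Topol.} {\bf 2} (2009), 373--379.
\item[3.] V. Fock and A. Goncharov, Moduli spaces of local systems and higher Teichm\"uller theory, {\it Publ. Math. IH\'ES\/} {\bf 103} (2006), 1--211.
\item[4.] D. Gaiotto, G. Moore and A. Neitzke, Spectral networks, {\it Ann. Henri Poincar\'e\/} {\bf 14} (2013), 1643--1731.
\item[5.] W. Goldman, The symplectic nature of fundamental groups of surfaces, {\it Adv. Math.} {\bf 54} (1984), 200--225.
\item[6.] M. Gromov and R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, {\it Publ. Math. IH\'ES\/} {\bf 76} (1992), 165--246.
\item[7.] I. Kaplansky, Maximal fields with valuations, {\it Duke Math. J.} {\bf 9} (1942), 303--321.
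\item[8.] L. Katzarkov, A. Noll, P. Pandit and C. Simpson, Harmonic maps to buildings and singular perturbation theory, {\it Comm. Math. Phys.} {\bf 336} (2015), 853--903.
\item[9.] J. March\'e and C.-L. Simon, Valuations on the character variety: Newton polytopes and residual Poisson bracket, arXiv:2104.04340.
\item[10.] J. Milnor, {\it Introduction to algebraic K-theory}, Annals of Math. Studies {\bf 72}, Princeton, 1971.
\item[11.] A. Neeman, The topology of quotient varieties, {\it Annals of Math.} {\bf 122} (1985), 419--459.
\item[12.] A. Oswal, Bi-algebraicity in the rank one Riemann-Hilbert correspondence via o-minimality, {\it Adv. Math.} {\bf 448} (2024), 109704.
\item[13.] A. Papadopoulos and R. Penner, The Weil-Petersson symplectic structure at Thurston's boundary, {\it Trans. Amer. Math. Soc.} {\bf 335} (1993), 891--904.
\item[14.] J. Pila and J. Tsimerman, Ax-Schanuel and the rank one Riemann-Hilbert correspondence, arXiv:2610.09714.
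\item[15.] C. Simpson, Transcendental aspects of the Riemann-Hilbert correspondence, {\it Illinois J. Math.} {\bf 34} (1990), 368--391.
\item[16.] C. Simpson, Subspaces of moduli spaces of rank one local systems, {\it Ann. Sci. \'ENS\/} {\bf 26} (1993), 361--401.
\item[17.] C. Simpson, Moduli of representations of the fundamental group of a smooth projective variety I, II, {\it Publ. Math. IH\'ES\/} {\bf 79} (1994), 47--129, and {\bf 80} (1994), 5--79.
\item[18.] C. Simpson, The Hodge filtration on nonabelian cohomology, {\it Proc. Sympos. Pure Math.} {\bf 62}, Part 2 (1997), 217--281.
\item[19.] E. Vinberg, On invariants of a set of matrices, {\it J. Lie Theory\/} {\bf 6} (1996), 249--269.
\end{enumerate}

\end{document}
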